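\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prob}{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{A differentiation theorem for self-similar Cantor measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the natural measure on a missing digit Cantor set differentiates $L_2$, provided the base is large, few digits are missing, and the center of dilations is rational. The maximal operator over all dilations is of weak type $(2,2)$, although the Fourier transform of the measure does not tend to zero.
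\end{abstract}

\section{Introduction}
Maximal theorems for singular measures usually rest on the decay of the Fourier transform. For a compactly supported probability measure $\mu$, put
\[
\A_tf(x)=\int f(x+ty)\,d\mu(y),\qquad \M f=\sup_{t>0}\A_t|f|.
\]
Stein \cite{Stein} and Bourgain \cite{Bourgain} found the $L_p$ bounds for $\M$ in the case of spheres. Rubio de Francia \cite{RdF} showed that decay of order greater than $\frac12$ always implies such bounds, but no singular measure on the line decays that fast.

We say that $\mu$ \emph{differentiates} $L_p$ if $\A_tf\to f$ almost everywhere as $t\to0$ for every $f\in L_p$. The first Cantor measures on the line with this property and $p<\infty$ were constructed by \L aba and Pramanik \cite{LP}; Shmerkin and Suomala \cite{SS} improved the exponents. These measures are random at every scale and have power Fourier decay. The following question goes back to Aversa and Preiss, see the overview in \cite{Laba}.

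\begin{Prob}\label{Problem}
Can a self-similar Cantor measure, such as the middle-thirds measure, differentiate $L_p(\R)$ for some $p<\infty$?
\end{Prob}

The closest result is due to \L aba.
\begin{Th}[\cite{Laba}]
For any $p\geq2$ and $\delta>0$, there are self-similar Cantor measures with a large integer base such that $\|\M f\|_p\lesssim\|(1-\Delta)^{\delta/2}f\|_p$.
\end{Th}
The loss of derivatives prevents one from deducing differentiation, and even from showing that a set containing a scaled copy of the Cantor set around every point has positive measure. Hochman \cite{Hochman} estimated the dimension of such sets from below. For some Cantor sets they may be null, by an example of M\'ath\'e (see \cite{Keleti}). Recently, Brokering Pinilla, Iosevich, and Krause \cite{BIK} proved differentiation of $L_2$ for Cantor measures in base $b$ along the single sequence $t=b^{-j}$.

\subsection{Missing digit measures}
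Let $\mathcal D\subsetneq\{0,\ldots,b-1\}$ and $y_0\in\R$. From now on, $\mu$ is the distribution of $y_0+\sum_{j\geq1}d_jb^{-j}$, where the $d_j$ are independent and uniform on $\mathcal D$. It is the normalized Hausdorff measure on a self-similar Cantor set $\mathcal C$ of dimension less than one. Since $|\hat\mu(nb^j)|=|\hat\mu(n)|$ for $n\in\Z$ and $j\geq0$, it has no Fourier decay.

\begin{Th}\label{Main}
For every $\kappa\in(0,1)$ there exists $b_0$ with the following property. If $b\geq b_0$, $b-\#\mathcal D\leq b^{1-\kappa}$, and $y_0$ is rational, then $\M$ is of weak type $(2,2)$ and is bounded on $L_p(\R)$ for all $p>2$.
\end{Th}

\begin{Cor}\label{Diff}
Under the same assumptions, $\mu$ differentiates $L_{2,\mathrm{loc}}(\R)$. If a measurable set $E$ contains a copy $x+t(x)\mathcal C$, $t(x)>0$, for every $x$ in a measurable set $F$, then $|F|\lesssim|E|$.
\end{Cor}

Thus, self-similar Cantor measures can differentiate $L_2$: it suffices to delete one digit in a large base. The particular case of the middle-thirds measure is not covered by our method.

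\subsection{The periodic model}
Write $e(x)=e^{2\pi ix}$. The \emph{weight} $w(\eta)$ is the number of non-zero digits in the balanced base $b$ expansion of the integer nearest to $\eta$ (see Section~\ref{Digits}). Most of the work goes into the following estimate on $\R/\Z$.

\begin{Th}\label{Periodic}
Let $q\geq C/\kappa$ be even, let $b\geq b_0(\kappa,q)$, and let $\mathcal D,y_0$ be as in Theorem~\ref{Main}. Let $f$ be a trigonometric polynomial with $W$-separated spectrum, $T\subset[1/W,\infty)$, $k\geq0$, and
$s^2=\sup_{t\in T}\sum_{w(t\xi)\leq k}|\hat f(\xi)|^2$. Then
\[
\Big\|\sup_{t\in T}|\A_tf|\Big\|_q\lesssim s^{1/2}\|f\|_2^{1/2}+b^{-\kappa k/8}\|f\|_2 .
\]
\end{Th}

The multiplier $\hat\mu$ decays exponentially in the weight, so one may lose an exponential factor on frequencies of weight $k$. Chaining \cite{Dudley} together with Bonami's estimate for sums of lacunary numbers \cite{Bonami} loses $k^{Ck}$. To do better, we use a Littlewood--Paley decomposition of finite order, in the spirit of \cite{SjSj}, and pass to intervals on which three frequencies determine $t$ up to $O(k^{1/4})$ parameters. Theorem~\ref{Main} then follows from a decomposition into trees, where the number of trees is controlled by a telescoping energy, much as in \cite{LT}.

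The letter $C$ denotes absolute constants; in particular, they do not depend on $b$ or $q$. The constants in $\lesssim$ may depend on $\kappa,q,b,\mathcal D,y_0$. We first fix $q$ and then take $b$ large in terms of $q$ and $\kappa$.

\section{Fourier analytic part}
\subsection{Digits}\label{Digits}
Let $\di u=\dist(u,\Z)$. For $\eta\in\R$ and $a\in\Z$, write $\eta/b^a=N_a+\rho_a$ with $N_a\in\Z$ and $\rho_a\in[-\frac12,\frac12)$. The digit of $\eta$ at position $a$ is
\[
c_a=N_a-bN_{a+1}=b\rho_{a+1}-\rho_a.
\]
Then $|c_a|\leq\frac{b+1}2$, $\eta=\sum c_ab^a$, and $w(\eta)=\#\{a\geq0\mid c_a\neq0\}$. The formula for $c_a$ gives
\begin{align}
c_{j-1}\neq0\ &\Longrightarrow\ \di{\eta/b^j}\geq\tfrac1{2b},\label{D1}\\
\di{\eta/b^j}>\tfrac12b^{-R}\ &\Longrightarrow\ c_a\neq0\ \hbox{ for some }a\in[j-R,j).\label{D2}
\end{align}
We call the integers $j\geq1$ \emph{levels}. The assumption of \eqref{D2} holds on at most $R(w(\eta)+1)$ levels. Consequently,
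\begin{equation}\label{D3}
w(\eta+\eta')\leq2w(\eta)+2w(\eta')+4,\qquad w(\eta/b)\leq w(\eta)\leq\log_b(2+|\eta|)+2.
\end{equation}
Let $\Lambda_m$ be the closed set of sums of at most $m$ terms $cb^a$ with distinct $a\in\Z$ and integers $|c|\leq\frac{b+1}2$. The ratio of such a sum to its leading term lies in $[\frac14,\frac74]$.

\subsection{Splitting the multiplier}
The multiplier of $\A_t$ is $M(t\xi)$, where $M(\eta)=e(y_0\eta)\prod_{j\geq1}m(\eta/b^j)$ and $m(u)$ is the mean of $e(du)$ over $d\in\mathcal D$. Let $\chi$ be the periodic piecewise linear cutoff that equals $1$ for $\di u\leq\frac1{20b}$ and $0$ for $\di u\geq\frac1{10b}$. Put
\[
G(u)=1+b^{\kappa/4}\di u,\qquad h(u)=m(u)\frac{G(u)}{G(bu)},\qquad H=h\chi+zb^{\kappa/4}h(1-\chi).
\]
Here $z$ is a variable on the unit circle, and $[z^k]$ will denote the coefficient of $z^k$. The factors $G$ telescope, so
\begin{equation}\label{Levels}
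M=\sum_{k\geq0}b^{-\kappa k/4}M_k,\qquad M_k(\eta)=e(y_0\eta)G(\eta)\,[z^k]\prod_{j\geq1}H(\eta/b^j).
\end{equation}
For a periodic function $\varphi$, let $\|\varphi\|_*^2=\sum_{i=0}^{b-1}\sup|\varphi|^2$, where the supremum is over $u\in[\frac ib,\frac{i+1}b]$ and $|z|=1$. A translation changes this norm at most by a factor of $2$.

\begin{Le}
We have $H(0)=1$, $\|H\|_*\leq C$, and $|H(u)|\leq1$ for $\di u\leq\frac1{20b}$. The function $H$ is $b^2$-Lipschitz.
\end{Le}
\begin{proof}
Let $m_0(u)=b^{-1}\sum_{d=0}^{b-1}e(du)$. Since $|m_0(u)|\leq C\di{bu}/(b\di u)$,
\[
|m_0(u)|\frac{G(u)}{G(bu)}\leq\frac{Cb^{-\kappa/4}}{b\di u}+\frac Cb .
\]
For a polynomial $\varphi$ of degree less than $b$, Bernstein's inequality gives $\|\varphi\|_*^2\leq b\|\varphi\|_2^2+2\|\varphi\|_2\|\varphi'\|_2\leq Cb\|\varphi\|_2^2$. Thus $\|m-m_0\|_*\leq Cb^{-\kappa/2}$, and $\|h(1-\chi)\|_*\leq Cb^{-\kappa/4}$. On the support of $\chi$ we have $G(u)\leq G(bu)$, so $|h|\leq1$. Finally, $|H'|\leq Cb^{1+3\kappa/4}$.
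\end{proof}

We need a class of multipliers that allows us to expand the translates of $M_k$. Put
\[
B(u,v)=H(u+v)-H(u)H(v),\qquad\omega_R(u)=\min\big(1,(b^R\di u-1)_+\big).
\]
For $v\in[-\frac12,\frac12)$, let $v_R$ be the nearest multiple of $b^{-R}$, with ties broken towards zero. Fix $\delta\in(0,1]$; it will be chosen later, and the constants $C$ do not depend on it. A \emph{mark} of size $R\geq2$ is a function
\[
\varphi_{R,v}(u)=b^{(R-4)\delta}\big(\omega_R(u)B(u,v_R)-\omega_{R-1}(u)B(u,v_{R-1})\big),
\]
where the second term is omitted if $R=2$. There are at most $b^{2R}$ marks of size $R$. The function $B$ is $Cb^2$-Lipschitz and vanishes when $u=0$ or $v=0$, so the $*$-norm of the expression in brackets is at most $C\min(1,b^{4-R})$. Therefore $\|\varphi_{R,v}\|_*\leq C$. A mark is $b^{CR}$-Lipschitz and vanishes for $\di u\leq b^{-R}$. It vanishes identically if $\di v\leq\frac12b^{-R}$.

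\begin{Def}
Let $n\geq1$ and $0\leq l\leq n$. Assign marks $\varphi_j$ of total size at most $n$ to some levels $j$, and put $\varphi_j=H$ on the other levels. The function
\[
\sigma(\eta)=e(y_0\eta)G(\eta)\,[z^l]\prod_{j\geq1}\varphi_j(\eta/b^j)
\]
is called a piece of size $n$.
\end{Def}
For $k\geq1$, the function $M_k$ is a piece of size $k$. By \eqref{D1}, each $M_k$ is supported in $\{w\leq k\}$. Similarly,
\begin{equation}\label{Support}
\sigma(\eta)\neq0\ \Longrightarrow\ w(\eta)\leq\#\big\{j\geq1\mid\di{\eta/b^j}\geq\tfrac1{10b}\big\}\leq2n.
\end{equation}
In this case all factors in the product are bounded by $C$, and by \eqref{D2} all but $Cn$ of them are bounded by $1$. Hence $|\sigma|\lesssim C^n$. Moreover, a perturbation of the factors of total magnitude $\eps\leq1$ changes the product by at most $C^n\eps$. In particular, the Lipschitz constant of $\sigma$ is $\lesssim b^{Cn}$.

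The next lemma is a version of Hoeffding's decomposition \cite{Hoeffding}.
\begin{Le}\label{Translate}
Let $k\geq1$, $P\in\Z$, $w(P)\leq k$, and $b^\delta\geq16$. Then $M_k(P+\eta)=\sum_\sigma\lambda_\sigma\sigma(\eta)$, where the $\sigma$ are pieces of sizes $n_\sigma\geq k$, finitely many of each size, and
\[
\sum_\sigma|\lambda_\sigma|b^{\delta n_\sigma/2}\leq b^{C\delta k}.
\]
If $\lambda_\sigma\sigma(\eta)\neq0$, then $w(P+\eta)\leq k$.
\end{Le}
\begin{proof}
Let $u_j=\eta/b^j$ and $v_j=P/b^j$ modulo $1$. Substitute
\[
H(u_j+v_j)=H(u_j)H(v_j)+\sum_{R\geq2}b^{(4-R)\delta}\varphi_{R,v_j}(u_j)
\]
into \eqref{Levels} and expand. A choice of $l\leq k$ and of marks of sizes $R_j$ gives a piece of size $k+\sum R_j$ with
\[
\lambda_\sigma=e(y_0P)\prod_{j\ \mathrm{marked}}b^{(4-R_j)\delta}\cdot[z^{k-l}]\prod_{j\ \mathrm{unmarked}}H(v_j).
\]
The last factor is at most $C^k$ in modulus. Let $R(j)$ be the least $R\geq2$ with $\di{v_j}>\frac12b^{-R}$. The sum in question is at most
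\[
C^kb^{\delta k/2}\prod_j\big(1+2b^{(4-R(j)/2)\delta}\big).
\]
This does not exceed $b^{C\delta k}$, because $R(j)\leq R$ on at most $R(k+1)$ levels.

Let $\lambda_\sigma\sigma(\eta)\neq0$. Then, on all but $k$ levels, the term chosen in the expansion does not vanish at $z=0$. On such a level, marked or not, $\di{u_j+v_j}\leq\frac1{5b}+b^{-2}<\frac1{2b}$. It remains to use \eqref{D1}.
\end{proof}

\subsection{Lacunary spectra}
\begin{Le}\label{LittlewoodPaley}
Let $K\geq1$. For $i=1,\ldots,N$, let $\theta_i\neq0$ and let $\Pa_i$ be a finite family of disjoint intervals with $\dist(I,\theta_i\Lambda_m)\leq K|I|$. If the trigonometric polynomials $F_{i,I}$ have spectra in $I$, then
\[
\Big\|\max_i\Big|\sum_{I\in\Pa_i}F_{i,I}\Big|\Big\|_q\leq(Kb\log3N)^{C(m+1)}\Big\|\max_i\Big(\sum_{I\in\Pa_i}|F_{i,I}|^2\Big)^{1/2}\Big\|_q .
\]
\end{Le}
\begin{proof}
Suppose first that $g_{i\nu a}$ has spectrum in $\{r_a\leq|\xi-x|\leq r_a'\}$, where $r_{a+1}\geq4r_a'$. The center $x$ and the radii may depend on $i$ and $\nu$. We claim that
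\begin{equation}\label{OneStep}
\Big\|\max_i\Big(\sum_\nu\Big|\sum_ag_{i\nu a}\Big|^2\Big)^{1/2}\Big\|_q\leq b\log3N\,\Big\|\max_i\Big(\sum_{\nu,a}|g_{i\nu a}|^2\Big)^{1/2}\Big\|_q .
\end{equation}
For fixed $i,\nu$, only $C$ non-zero summands have $r_a<10$. For the others, we round $x$ to an integer and move it to $0$ by a modulation. Then $g_{i\nu a}=\psi_a*g_{i\nu a}$, where $\hat\psi_a(\xi)=\phi(\xi/r_a')-\phi(2\xi/r_a)$ and $\phi$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We have $\sum_a|\hat\psi_a|^2\leq C$ and $\sum_a|\psi_a'(y)|\leq C\di y^{-2}$. So, for each $i$, the summation over $a$ is a Hilbert space valued Calder\'on--Zygmund operator, and its norm on $L_p$, $p\geq2$, is at most $Cp$. The direct sum of these operators has the same bound on $L_p(\ell_p(\ell_2))$ and the same kernel estimate. By the Benedek--Calder\'on--Panzone theorem \cite[Section 5.6]{Grafakos}, its norm on $L_q(\ell_p(\ell_2))$ is at most $C_qp$. The choice $p=2q+\log N$ gives \eqref{OneStep}.

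We prove the lemma by induction on $m$, with an additional $\ell_2$-index $\nu$ as in \eqref{OneStep} and with sets $x+\theta\Lambda_m$ depending on $i,\nu$. Since the intervals are disjoint, those with $\dist(I,x)\leq4K|I|$ split into $CK$ families to which \eqref{OneStep} applies. This settles the case $m=0$. Any other interval is $K|I|$-close to a point $x+\theta\lambda$ with $\lambda\in\Lambda_m$, and $|\xi-x|/|\theta\lambda|\in[\frac12,2]$ on it. Group these intervals according to the leading term $cb^a$ of $\lambda$. For each of the at most $b+1$ values of $c$, inequality \eqref{OneStep} applies to the sum over $a$. The intervals of one group are close to $x+\theta cb^a+\theta\Lambda_{m-1}$, so we may use the induction hypothesis with the index $(\nu,a)$.
\end{proof}

We write $\sigma(a\D+\beta)$ for the Fourier multiplier with the symbol $\sigma(a\xi+\beta)$.
\begin{Le}\label{Hyper}
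Let $g$ be a trigonometric polynomial with $W$-separated spectrum, $a\geq\frac1{2W}$, $\beta\in\R$, and $n\geq1$.
\begin{enumerate}
\item If $w(a\xi+\beta)\leq2n$ on the spectrum of $g$, then $\|g\|_p\leq(pb)^{Cn}\|g\|_2$ for all even $p$.
\item If $\sigma$ is a piece of size $n$, then $\|\sigma(a\D+\beta)g\|_q\lesssim b^{n/q}\|g\|_2$.
\end{enumerate}
\end{Le}
\begin{proof}
Let $E_j(c)\geq0$ and $\sum_cE_j(c)^2\leq1$ for every $j$. Then
\begin{equation}\label{Bonami}
\Big\|\sum_{P\in\Z,\ w(P)\leq n}x_Pe(P\,\cdot)\prod_{j\colon c_j(P)\neq0}E_j(c_j(P))\Big\|_p\leq(Cp)^n\|x\|_{\ell_2}.
\end{equation}
Indeed, the integers with leading position $j$ satisfy $b^j\leq2|P|\leq b^{j+1}$. We use the Littlewood--Paley inequality, with constant $Cp$, in $j$. Then we use the triangle and Cauchy--Schwarz inequalities in the value of the leading digit, and induction on $n$.

After splitting $g$ in two, we may assume that the map $P(\xi)=N_0(a\xi+\beta)$ is injective on the spectrum. If two sums of $p/2$ frequencies are equal, then the corresponding sums of the $P(\xi)$ differ by at most $p/2$. Therefore,
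\[
\|g\|_p^p\leq(p+1)\Big\|\sum_\xi|\hat g(\xi)|e(P(\xi)\,\cdot)\Big\|_p^p .
\]
The first claim follows from \eqref{Bonami} with $E_j=(2b)^{-1/2}$. For the second, take
\[
E_j(c)=C^{-1}\sup_{|\rho|\leq1/2,\ |z|=1}\big|\varphi_{j+1}\big((c+\rho)/b\big)\big|.
\]
This is admissible since $\|\varphi_{j+1}\|_*\leq C$, and $|\sigma|\lesssim C^n\prod_{j\geq0,\,c_j\neq0}E_j(c_j)$. We get the constant $(Cq)^{Cn}\leq b^{n/q}$.
\end{proof}

If $g_1,\ldots,g_N$ are as in the first claim, each with its own $a$ and $\beta$, then the choice $p\asymp q+\log N$ yields
\begin{equation}\label{Union}
\big\|\max_i|g_i|\big\|_q\leq(b\log3N)^{Cn}\max_i\|g_i\|_2 .
\end{equation}

\section{Combinatorial part}
\subsection{Almost vanishing sums}
\begin{Le}\label{Vanishing}
Let $x_i\in\R$, $a_i\in\Z$, and $|\sum_{i=1}^nx_ib^{a_i}|\leq K$. The terms can be reordered and split into groups whose sums do not exceed $2K$ in modulus. The splitting and the differences of the exponents $a_i$ inside each group are determined by the reordered sequence $(x_i)$ and by one of $C^n$ codes.
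\end{Le}
\begin{proof}
Start with singletons. As long as there are two groups with non-zero sums whose moduli have ratio in $[\frac13,3]$, merge them. At the end, the moduli of the non-zero sums decrease faster than powers of $3$, so the largest one is at most $2K$. Since $b>9$, there is at most one relative shift of the exponents for which two given groups can be merged. The code is the plane binary forest that records the merges, and the new order is the order of its leaves.
\end{proof}

\subsection{Moving blocks of digits}
Let $\varpi$ be an eventual period of the sequence $b^a$ modulo the denominator of $y_0$. For $J\in\Z^c$, we put $J_0=0$. A \emph{floating piece} is defined in the same way as a piece, but each mark has an address $(i,d)\in\{0,\ldots,c\}\times\Z$ instead of a level. Placing the marks on the levels $J_i+d$, we get a piece $\sigma_J$. We consider only those $J$ for which these levels are positive and distinct.

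\begin{Def}
Let $\Delta\subset\Z$. Vectors $J,J'\in\Z^c$ are $\Delta$-equivalent if $J\equiv J'\pmod\varpi$ and, for all $0\leq i,i'\leq c$, the numbers $J_i-J_{i'}$ and $J_i'-J'_{i'}$ either coincide or lie in the same component of $\R\setminus\Delta$.
\end{Def}

\begin{Le}\label{Cells}
Let $\sigma$ be a floating piece of size $n$, let $x_1,\ldots,x_c\in\R$, and let $L\geq C(n+c)$ be an integer. There exists $\Delta\subset\Z$ with $\#\Delta\leq L^{C(c+1)}$ such that
\[
\Big|\sigma_J\Big(\sum x_ib^{J_i}+\beta\Big)-\sigma_{J'}\Big(\sum x_ib^{J_i'}+\beta\Big)\Big|\lesssim b^{-L/8}
\]
whenever $|\beta|\leq1$ and $J,J'$ are $\Delta$-equivalent.
\end{Le}
\begin{proof}
We may assume that $L$ is large in terms of $b$ and $y_0$. The \emph{head} of a real number is the set of positions of its first $3L$ non-zero digits, or of all of them if there are fewer. Split the terms $x_ib^{J_i}$ into singletons. As long as there are two groups whose sums have heads at distance at most $L$, merge the first such pair.

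A merge leaves at most $L^4$ possibilities for the relative shift of the two groups. Thus the sum of any group that appears has the form $xb^{J_i}$, where $i$ is its least index and $x$ belongs to a set of at most $L^{C(c+1)}$ numbers that does not depend on $J$. Let $E$ consist of $0$, of the numbers $d$ in the addresses, and of the heads of all these $x$. Put $\Delta=(E-E+[-L,L])\cap\Z$.

Let $J$ and $J'$ be $\Delta$-equivalent. For $d,d'\in E$, the difference $(J_i+d)-(J_{i'}+d')$ and its analog for $J'$ are equal, or both exceed $L$, or both are less than $-L$. So the two processes make the same merges with the same relative shifts. Denote the two arguments in the statement by $\eta$ and $\eta'$.

\emph{Case 1: some final sum has $3L$ non-zero digits at positions $\geq-L$.} Choose the sum for which the position $a_*$ of the $3L$-th digit is the largest. At least $L$ of its non-zero digits have positions $a\geq a_*+2L\geq L$. The other sums have no non-zero digits in $[a-L,a+L]$. By \eqref{D1} and \eqref{D2},
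\[
\di{\eta/b^{a+1}}\geq\tfrac1{2b}-(c+1)b^{-L}>\tfrac1{10b}.
\]
Hence $\sigma_J(\eta)=0$ by \eqref{Support}. The same applies to $J'$.

\emph{Case 2: there is no such sum.} Then $\eta=\beta+\sum c_ab^a+O(cb^{-L})$, where $a$ runs through the heads of the final sums and $c_a$ are the corresponding digits. Call these positions, the marked levels, and $0$ \emph{special}. For $J$ and $J'$, the special positions come in the same order, carry the same digits and marks, and are congruent modulo $\varpi$. Distances not exceeding $L$ between them are the same.

For a level $j$, let $a(j)$ be the largest special position not exceeding $j$. If $j-a(j)\leq L/2$, we match $j$ with the level $j'$ lying at the same distance above the corresponding special position for $J'$. Then $\di{\eta/b^j-\eta'/b^{j'}}\leq CLb^{-L}$. There are at most $L^C$ such levels. The remaining levels are unmarked, and $\di{\eta/b^j}\leq CLb^{a(j)+1-j}$ on them, so the sum of $|H(\eta/b^j)-1|$ over these levels is at most $L^Cb^{3-L/2}$. The same is true for $J'$. Thus the factors of the two products differ by at most $b^{-L/4}$ in total.

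Finally, $\eta-\eta'$ is within $CLb^{-L}$ of a multiple of the denominator of $y_0$. This takes care of the factor $e(y_0\eta)G(\eta)$. The lemma follows from the remark after \eqref{Support}.
\end{proof}

\subsection{A rough net}
We will twice use the following fact, proved by a greedy choice: if $\nu$ is a finitely supported measure on $\Z$ and $\rho>0$, then
\begin{equation}\label{Quantiles}
\hbox{$\Z$ splits into at most $2\nu(\Z)/\rho+1$ intervals, each a point or of measure $\leq\rho$.}
\end{equation}
In this subsection and in the next section, $f$ and $T$ are as in Theorem~\ref{Periodic}, $\|f\|_2=1$, $\hat f(0)=0$, and $k\geq1$. We put
\[
\pi=|\hat f|^2,\qquad F_t=M_k(t\D)f,\qquad R(t)=\{\xi\mid\hat f(\xi)\neq0,\ w(t\xi)\leq k\},
\]
and regard $\pi$ as a probability measure on $\Z$.

\begin{Le}\label{Net}
For $0<\eps\leq1$, the set $\{F_t\}_{t\in T}$ contains an $\eps$-net in $L_2$ of cardinality $N$, where $\log N\lesssim(k+\log\frac1\eps)^4$.
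\end{Le}
\begin{proof}
Consider a finite $\eps$-separated family. Let $\rho\asymp\eps^2b^{-Ck}$ be sufficiently small. All members but one satisfy $\pi(R(t))\geq\rho$. Let $x(t)$ be the largest $x$ with $\pi(R(t)\cap\{|\xi|\geq x\})\geq\rho$. By averaging, a proportion $\rho$ of the members share a point $\xi_1\in R(t)$ with $|\xi_1|\geq x(t)$. For them, $\pi(R(t)\cap\{|\xi|>|\xi_1|\})<\rho$.

Write $t\xi_1=\sum_{i=1}^cc_ib^{J_i}+\beta$, where $c\leq k$, the $c_i$ are digits, and $|\beta|\leq\frac12$. Keeping a further proportion $\rho(Cb\varpi)^{-k}$, we may fix $c$, the $c_i$, and $J$ modulo $\varpi$, and fix $\beta$ up to $\rho$. For $|\xi|\leq|\xi_1|$, apply Lemma~\ref{Cells} to $M_k$ with $x_i=c_i\xi/\xi_1$ and $L\asymp k+\log\frac1\eps$ so large that the error is less than $\rho$. We get sets $\Delta(\xi)$.

Apply \eqref{Quantiles} to $\nu(\{d\})=\pi\{\xi\mid d\in\Delta(\xi)\}$. Suppose that for two members all the differences $J_i-J_{i'}$ fall into the same intervals. Then their vectors are $\Delta(\xi)$-equivalent for all $\xi$ outside a set of measure $(k+1)^2\rho$, so the members are less than $\eps$ apart. Hence at most $(3L^{C(k+1)}/\rho)^{(k+1)^2}$ members remain.
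\end{proof}

\section{Proof of Theorem~\ref{Periodic}}
We will show that if $\pi(R(t))\leq s^2$ for all $t\in T$, then
\begin{equation}\label{MainInequality}
\Big\|\sup_{t\in T}|F_t|\Big\|_q\lesssim b^{Ck/q}s^{1/2}.
\end{equation}
The theorem follows by summation in \eqref{Levels}. Indeed, $M_k(0)=0$ for $k\geq1$, and $M_0(t\D)f$ involves only the at most two frequencies with $|\xi|\leq W/2$.

\subsection{Reduction to an interval}
Take the nets of Lemma~\ref{Net} with $\eps=2^{-i}$, $i\geq k^2$. The increments between consecutive nets have $L_2$ norms $\lesssim\min(2^{-i},C^ks)\leq C^k2^{-i/2}s^{1/2}$. By \eqref{Union}, their total contribution is $\lesssim s^{1/2}$. So we may assume that $T$ is finite and $\log\#T\lesssim k^8$. Put
\[
U(f,T,\alpha)=\Big\|\max_{t\in T}|F_t|\,\pi(R(t))^{-\alpha}\Big\|_q,
\]
omitting the members with $R(t)=\varnothing$. It suffices to prove that $U(f,T,\frac14)\lesssim b^{Ck/q}$. We will use two simple principles.

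{\bf Averaging.} For finitely many functions $X_i\geq0$ and sets $S_i$ of positive measure, $\max_iX_i^q\leq\sum_\xi\pi(\xi)\max_{i\colon\xi\in S_i}X_i^q/\pi(S_i)$. Thus we may assume that all the $S_i$ share a point, at the cost of dividing $X_i$ by $\pi(S_i)^{1/q}$.

{\bf Splitting.} Let $\Pa(t)$ be families of disjoint intervals, and let every integer lie in at most $\Gamma$ intervals of $\bigcup_t\Pa(t)$. Let $F_{t,I}$ be the part of $F_t$ with spectrum in $I$, and let $f_I$ be the normalized part of $f$. For $\alpha\leq\frac12-\frac1q$,
\begin{equation}\label{Splitting}
\Big\|\max_t\pi(R(t))^{-\alpha}\Big(\sum_{I\in\Pa(t)}|F_{t,I}|^2\Big)^{1/2}\Big\|_q\leq\Gamma^{1/q}\max_IU\big(f_I,\{t\mid I\in\Pa(t)\},\alpha\big).
\end{equation}
Indeed, let $Z_I$ be the maximal function whose norm appears on the right. By H\"older's inequality,
\[
\sum_{I\in\Pa(t)}|F_{t,I}|^2\leq\sum_{I\in\Pa(t)}\pi(I)^{1-2\alpha}\pi(R(t)\cap I)^{2\alpha}Z_I^2\leq\pi(R(t))^{2\alpha}\Big(\sum_I\pi(I)Z_I^q\Big)^{2/q}.
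\]

By Lemma~\ref{LittlewoodPaley} with $m=0$ and by \eqref{Splitting}, we may assume that the spectrum of $f$ lies in one band $[2^a,2^{a+1})$ or $[-2^{a+1},-2^a)$. By averaging, it suffices to estimate $U(f,T,\frac14+\frac1q)$ when all the sets $R(t)$ share a point $\xi_1$.

Let $m=\lceil k^{3/4}\rceil$. Write $t\xi_1=P_1+\beta_1$ with $P_1=N_0(t\xi_1)$. Let $\Sigma(t)$ consist of $1$ and of all non-zero sums of at most $m$ terms of the digit expansion of $P_1$. It has at most $(k+1)^m$ elements. Consider the $1$-Lipschitz function
\[
d_t(\xi)=\min_{\Theta\in\Sigma(t)}\dist\big(\xi,\tfrac{\xi_1}{\Theta}\Lambda_m\big),
\]
and note that $d_t(\xi_1)=0$. Let $\Pa(t)$ consist of the maximal dyadic intervals $I$ meeting the spectrum such that either $|I|=1$, or $|I|>1$ and $100k|I|\leq\inf_Id_t$. By maximality, $d_t\leq Ck|I|$ on $I$.

\begin{Le}
Every integer belongs to at most $b^{Cm}$ intervals of $\bigcup_t\Pa(t)$.
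\end{Le}
\begin{proof}
Let $r=\xi/\xi_1$ and $d_t(\xi)=|\xi_1||r\Theta-\lambda|/|\Theta|$, where $\Theta\in\Sigma(t)$ and $\lambda\in\Lambda_m$. Apply Lemma~\ref{Vanishing} to the terms of $r\Theta-\lambda$ with $K=|r\Theta-\lambda|$. Let $r\Theta'-\lambda'$ be the sum of the group that contains the leading term of $\Theta$. Then $\Theta'\in\Sigma(t)$ and $|\Theta'|\geq|\Theta|/7$, so
\[
d_t(\xi)\leq|\xi_1||r\Theta'-\lambda'|/|\Theta'|\leq14d_t(\xi).
\]
The middle quantity does not change under a common shift of the exponents. So, for fixed $\xi$, it takes at most $b^{Cm}$ values as $t$ varies. An interval of $\Pa(t)$ containing $\xi$ has length $1$ or length comparable to $d_t(\xi)/k$.
\end{proof}

Assign each $I\in\Pa(t)$ to some $\Theta\in\Sigma(t)$ with $\dist(I,\frac{\xi_1}\Theta\Lambda_m)\leq Ck|I|$. We apply the triangle inequality in $\Theta$, then Lemma~\ref{LittlewoodPaley} with the indices $(t,\Theta)$, and then \eqref{Splitting}. The total loss is $\exp(O(k^{3/4}\log2k))\lesssim b^{k/q}$.

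Thus we may replace $f$ by $f_I$ and assume that $I\in\Pa(t)$ for all $t\in T$. We keep $\xi_1$ and $d_t$, while $\pi$ and $R(t)$ now refer to the new $f$. If $f$ has only one frequency, the bound follows from Lemma~\ref{Hyper}. So we assume that $|I|>1$ and $|I|\geq W$.

\subsection{Reduction to few parameters}
By averaging, it suffices to estimate $U(f,T,\frac14+\frac2q)$ when all the sets $R(t)$ share a point $\xi_2\in I$. Write $t\xi_2=P+\beta$ with $P=N_0(t\xi_2)$, and let $r=\xi_2/\xi_1\in[\frac12,2]$. Then $|rP_1-P|\leq2$. Lemma~\ref{Vanishing} splits the at most $2k$ terms of this expression into groups with sums $r\Theta-\lambda$, where $|r\Theta-\lambda|\leq4$.

If a group has at most $m$ terms and $\Theta\neq0$, then
\[
100k|I|\leq d_t(\xi_2)\leq4|\xi_1/\Theta|.
\]
Also, $100|I|\leq d_t(\xi_2)\leq|\xi_1|$. Let $\tau$ be the sum of $\beta_1/\xi_1$ and of the numbers $\Theta/\xi_1$ over these small groups. There are at most $2k/m$ other groups. Hence
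\begin{equation}\label{Few}
t=\sum_{i=1}^c\theta_ib^{J_i}+\tau,\qquad c\leq2k^{1/4},\qquad|\tau||I|\leq\tfrac1{20},
\end{equation}
where the tuple $(\theta_i)$ belongs to a list of $b^{Ck}$ tuples that does not depend on $t$. For $\xi=\xi_2+\zeta\in I$, we have $t\xi=P+\eta$, where
\begin{equation}\label{Eta}
\eta=\sum_{i=1}^c\theta_i\zeta b^{J_i}+(\tau\zeta+\beta),\qquad|\tau\zeta+\beta|\leq1.
\end{equation}

Expand $M_k(P+\eta)$ by Lemma~\ref{Translate}. A \emph{member} is a pair $(t,\sigma)$ with $\lambda_\sigma\neq0$. Let $F$ be the result of applying the multiplier $\sigma(\eta)$ to $f$, and let $S$ be the spectrum of $F$. By Lemma~\ref{Translate}, $S\subset R(t)$. Let $X_n$ be the maximum of $|F|\pi(S)^{-1/4-2/q}$ over the members of size $n$ with $S\neq\varnothing$. We claim that
\begin{equation}\label{Xn}
\|X_n\|_q\lesssim b^{C_1n/q},\qquad n\geq k,
\end{equation}
with an absolute constant $C_1$. Since $|F_t|\pi(R(t))^{-1/4-2/q}\leq b^{C\delta k}\sup_nb^{-\delta n/2}X_n$, the choice $\delta=2(C_1+1)/q$ will then finish the proof of \eqref{MainInequality}.

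We average once more and assume that all the sets $S$ share a point $\xi_3$. The exponent becomes $\frac14+\frac3q$. Let $\eta_3$ be the value of \eqref{Eta} at $\xi_3=\xi_2+\zeta_3$. By \eqref{Support}, $w(\eta_3)\leq2n$. Apply Lemma~\ref{Vanishing} with $K=2$ to
\[
\sum_i\theta_i\zeta_3b^{J_i}-\sum_{a\geq0}c_a(\eta_3)b^a .
\]
For a given tuple $(\theta_i)$, there are at most $c!\,b^{Cn}\leq b^{C'n}$ reordered sequences of coefficients and codes. A group that consists of digit terms only can contain no position but $0$, since its sum is at most $4$ in modulus. So every non-zero digit of $\eta_3$ at a non-negative position has an address $(i,d)$, meaning that the position is $J_i+d$, and there are $b^{Cn}$ possibilities for the list of these addresses.

If a mark of size $R$ is placed on the level $j$, then $\di{\eta_3/b^j}>b^{-R}$. By \eqref{D2}, $j$ lies within $R$ of one of these positions or of $0$. The total size of the marks is at most $n$, so there are $b^{Cn}$ ways to choose them and attach them to at most $2n+1$ positions.

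Therefore the members fall into $\lesssim b^{Cn}$ classes. In each class the tuple $(\theta_i)$ and $J$ modulo $\varpi$ are fixed, and $\sigma=\sigma_J$ for a fixed floating piece. A member of a class is determined by $t$. The maximum over the classes costs a factor $b^{Cn/q}$. Since $\frac14+\frac3q<\frac13$, inequality \eqref{Xn} is a consequence of the following lemma.

\subsection{Estimate for one class}
\begin{Le}
Let $a\geq0$ be an integer. For the members of one class with $\pi(S)\leq2^{-a}$, we have $\big\|\max|F|\big\|_q\lesssim b^{Cn/q}2^{-a/3}$.
\end{Le}
\begin{proof}
Let $L=C(n^2+a)$. For each $\xi=\xi_2+\zeta$, Lemma~\ref{Cells} with $x_i=\theta_i\zeta$ provides a set $\Delta(\xi)$. For each pair $0\leq i,i'\leq c$, the difference $J_i-J_{i'}$ takes at most $\#T$ values. List them in increasing order and bisect the list repeatedly. We get a dyadic system of segments of depth at most $C\log(3\#T)$. A segment is \emph{free} for $\xi$ if it is a point or its convex hull misses $\Delta(\xi)$. The maximal free segments partition the list, and there are at most $L^{C(c+1)}\log(3\#T)$ of them.

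A \emph{box} $Q$ is a choice of one segment for each pair $(i,i')$. We write $J\in Q$ if all the differences lie in the corresponding segments. Let $\Xi_Q$ be the set of $\xi$ for which all segments of $Q$ are maximal free. For each $J$, the sets $\Xi_Q$ with $Q\ni J$ partition the spectrum. Recall that $c\leq2k^{1/4}$ and $\log\#T\lesssim k^8$. Hence each $J$ lies in $\lesssim b^{k/q}$ boxes, and
\begin{equation}\label{Overlap}
\sum_Q\pi(\Xi_Q)\leq\big(L^{C(c+1)}\log(3\#T)\big)^{(c+1)^2}\lesssim2^{n+a}.
\end{equation}

In each box that contains the vector of some member, pick one such vector $J^Q$. Let $F_{Q,\tau,\beta}$ be the result of applying to $f$ the multiplier
\[
{\bf1}_{\Xi_Q}(\xi)\,\sigma_{J^Q}\Big(\sum_i\theta_i\zeta b^{J^Q_i}+\tau\zeta+\beta\Big).
\]
By \eqref{Few}, the argument is an affine function of $\xi$ with slope at least $\frac1{2W}$, so Lemma~\ref{Hyper} applies. By Lemma~\ref{Cells}, a member with parameters $(J,\tau,\beta)$ satisfies $F=\sum_{Q\ni J}F_{Q,\tau,\beta}$ up to an error whose multiplier is $\lesssim b^{-L/8}$. By \eqref{Union}, the maximum of these errors has $L_q$ norm $\lesssim2^{-a}$.

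Fix $Q$ and let $(|I|\tau,\beta)\in[-1,1]^2$ run through the parameters of the members with $J\in Q$. Outside the spectrum $S$ of such a member, the multiplier above is $\lesssim b^{-L/8}$. Therefore, by Lemma~\ref{Hyper},
\[
\|F_{Q,\tau,\beta}\|_q\lesssim A,\qquad\hbox{where}\quad A=b^{n/q}\min\big(\pi(\Xi_Q),2^{-a}\big)^{1/2}.
\]
By the first part of that lemma, the map $(|I|\tau,\beta)\mapsto F_{Q,\tau,\beta}\in L_q$ has Lipschitz constant $\lesssim A'$, where $A'=b^{Cn}$. Chaining in this two-dimensional parameter set, starting from an $(A/A')$-net, gives
\[
\Big\|\max_{\tau,\beta}|F_{Q,\tau,\beta}|\Big\|_q^q\lesssim A^{q-2}(A')^2\leq b^{Cn}\pi(\Xi_Q)2^{-a(q-4)/2}.
\]
We sum over $Q$ using \eqref{Overlap} and obtain $\|\max|F|\|_q\lesssim b^{Cn/q}2^{-a(1/2-3/q)}$.
\end{proof}

\section{Proofs of Theorem~\ref{Main} and Corollary~\ref{Diff}}
Let $Y=|y_0|+1$. We say that $t$ \emph{fits} an interval $I$ if $|I|/(12Y)\leq t\leq|I|$. Put
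\[
\M_If(x)=\sup\big\{|\A_tf(x)|\ \big|\ t\hbox{ fits }I,\ [x-Yt,x+Yt]\subset I\big\}.
\]
This function is supported in $I$ and depends only on $f|_I$. By the one-third trick, $\M f\leq\sup_I\M_I|f|$, where $I$ runs through three shifted dyadic grids. We fix one of these grids.

A \emph{tree} $\T$ with the top $I_\T\in\T$ is a finite family of dyadic subintervals of $I_\T$ that contains, with each $I$, all the intervals between $I$ and $I_\T$. Let $\|r\|_I^2$ be the mean of $|r|^2$ over $I$. Let $\Pi^k_{I,t}$ be the orthogonal projection in $L_2(I)$ onto the span of the exponentials with frequencies $\xi\in|I|^{-1}\Z$ such that $w(t\xi)\leq k$. Define the seminorm
\[
E_k(r,I)=\sup_{t\ \mathrm{fits}\ I}\|\Pi^k_{I,t}r\|_I .
\]
Theorem~\ref{Periodic} and Lemma~\ref{Hyper} apply to Fourier series on $I$ and fitting $t$ after we split the spectrum into $\lceil12Y\rceil$ parts. All functions below are continuous.

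\subsection{Simple trees}
\begin{Def}
A function $p$ is $k$-simple on a tree $\St$ if either $\St$ consists of one interval, or $p$ is a finite sum $\sum a_\omega e(\omega x)$ whose real frequencies are $b^k/|I|$-separated for every $I\in\St$.
\end{Def}

\begin{Le}\label{Simple}
Let $k\geq1$ and let $p$ be $k$-simple on $\St$. If $\|p\|_I\leq1$ and $E_k(p,I)\leq b^{-k}$ for all $I\in\St$, then
\[
\Big\|\max_{I\in\St}\M_Ip\Big\|_{L_q(\R)}\lesssim b^{-\kappa k/64}|I_\St|^{1/q}.
\]
\end{Le}
\begin{proof}
If $\St$ is one interval, we apply Theorem~\ref{Periodic} to the periodic extension of $p|_{I_\St}$. The theorem passes to $L_2$ limits when $T$ is finite.

Consider the second case. Take $I\in\St$ and, for a moment, normalize it to $[0,1]$. Let $\omega^I$ be the point of $|I|^{-1}\Z$ nearest to $\omega$. The Fourier coefficient of $p|_I$ at $\omega^I$ equals
\[
a_\omega\int_0^1e\big((\omega-\omega^I)x\big)dx+\sum_{\omega'\neq\omega}\frac{a_{\omega'}(e(\omega')-1)}{2\pi i(\omega'-\omega^I)}.
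\]
The integral is at least $2/\pi$ in modulus. By the Montgomery--Vaughan inequality \cite{MV}, the matrix $(\omega'-\omega)^{-1}$, $\omega'\neq\omega$, has norm at most $\pi b^{-k}$. Replacing $\omega$ by $\omega^I$ changes its entries by $O(|\omega'-\omega|^{-2})$. Hence $\|a\|_{\ell_2}\leq C$ and
\begin{equation}\label{SmallPart}
\sum_{w(t\omega^I)\leq k}|a_\omega|^2\leq Cb^{-2k}\qquad\hbox{if $t$ fits }I\in\St.
\end{equation}

Now normalize $|I_\St|=1$. Multiply $e(\omega x)$ by a smooth cutoff that equals $1$ on $I_\St$ and is supported in the concentric interval of length $2$, and expand it there. We get $p=\sum_{\nu\in\Z}p_\nu$ on $I_\St$, where
\[
p_\nu=\sum_\omega a_\omega\gamma_{\omega,\nu}e(\omega_\nu x),\qquad\omega_\nu=\frac{\lfloor2\omega\rfloor+\nu}2,\qquad|\gamma_{\omega,\nu}|\leq\frac C{(1+|\nu|)^3}.
\]
The spectrum of the $2$-periodic polynomial $p_\nu$ is $1/|I|$-separated for all $I\in\St$. So Theorem~\ref{Periodic} applies to the set of all $t$ that fit some $I\in\St$.

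If $t$ fits $I$, then $|t\omega_\nu-t\omega^I|\leq|\nu|+1$. By \eqref{D3}, if $k\geq C$ and $|\nu|\leq b^{k/8}$, then $w(t\omega_\nu)\leq k/8$ implies $w(t\omega^I)\leq k$. For such $k$ and $\nu$, we use \eqref{SmallPart} and Theorem~\ref{Periodic} with $\lfloor k/8\rfloor$, and get the bound $(1+|\nu|)^{-3}b^{-\kappa k/64}$. In the other cases, the bound $(1+|\nu|)^{-3}$ given by the same theorem suffices.
\end{proof}

\subsection{Splitting into simple trees}
\begin{Le}\label{Structure}
Let $k\geq1$ and let $\|r\|_I\leq1$ for all $I$ in a tree $\T$. Then $\T$ splits into trees $\St$ with $\sum|I_\St|\lesssim b^{Ck}|I_\T|$, and there are functions $p_\St$, $k$-simple on $\St$, such that
\[
\|r-p_\St\|_I\leq5\quad\hbox{and}\quad E_k(r-p_\St,I)\leq2b^{-k},\qquad I\in\St.
\]
\end{Le}
\begin{proof}
It suffices to split the part of $\T$ that remains after we delete all subintervals of some \emph{exceptional} dyadic intervals, whose union has measure at most $|I_\T|/2$. Indeed, the construction can then be repeated inside the maximal exceptional intervals. Put $\eps=b^{-k}$ and $R=16b^{2k}$.

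\emph{Step 1: greedy approximation.} The pair $(I_\T,0)$ has generation $0$. Given a pair $(I',u)$ of generation $g<R$, consider the maximal $I\in\T$, $I\subset I'$, such that
\[
\|r-u\|_I>4\qquad\hbox{or}\qquad E_k(r-u,I)>\eps.
\]
The intervals of $\T$ that lie in $I'$ but in none of these $I$ form a tree $\T(I',u)$, possibly empty. If $\|r-u\|_I>4$, we declare $I$ exceptional. Otherwise, we choose a fitting $t_v$ and a finite part $v$ of the series $\Pi_{I,t_v}^k(r-u)$ with $\eps<\|v\|_I\leq4$. We regard $v$ as a function on $\R$ and give the pair $(I,u+v)$ generation $g+1$. Note that
\[
\|r-u-v\|_I^2\leq\|r-u\|_I^2-\eps^2 .
\]
Let $m_g$ be the total length of generation $g$, and let $m_*$ be the total length of the exceptional intervals. Telescoping, we get $16m_*+\eps^2(m_1+\ldots+m_R)\leq|I_\T|$. The sequence $m_g$ does not increase, so $m_*$ and $m_R$ are at most $|I_\T|/16$. We declare the intervals of generation $R$ exceptional as well.

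By Lemma~\ref{Hyper}, the mean of $|v|^4$ is $\lesssim b^{Ck}$. Consider the set of points of $I$ where the Hardy--Littlewood maximal function of $|v|^4$ exceeds $K^4$. For a suitable $K\lesssim b^{Ck}$, the union of these sets over all $v$ has measure at most $|I_\T|/16$. We declare the dyadic intervals contained in this union exceptional.

It remains to split each non-empty tree $\T(I',u)$ with non-exceptional top, using exceptional intervals of total measure at most $|I'|/(4R)$. We normalize $I'$ to $[0,1]$. The function $u$ is a sum of at most $R$ functions $v$, $\|u\|_{I'}\leq5$, and the maximal function of $|u|^4$ is at most $(RK)^4$ at some point of $I'$. It suffices to find simple functions with $\|u-p_\St\|_I\leq\eps$ for $I\in\St$.

\emph{Step 2: periodization.} Let $\psi$ be a Schwartz function with integral $1$ and spectrum in $[-1,1]$. Put $\phi={\bf1}_{I'}*\Omega\psi(\Omega\,\cdot)$, and let $u'$ be the $1$-periodization of $\phi u$. Then
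\[
\|u-u'\|_{I'}\leq\sum_{n\in\Z}\|{\bf1}_{I'}-\phi\|_{L_4[n,n+1]}\|u\|_{L_4[n,n+1]}\leq CRK\Omega^{-1/4}.
\]
We choose $\Omega\lesssim b^{Ck}$ so that $\|u-u'\|_{I'}^2\leq\eps^2/(100R)$.

For each $v$, choose $\theta_v=t_v/b^a\in[\frac1{12Y},b]$ with an integer $a\geq0$. Every frequency $\xi$ of $u'$ is within $\Omega$ of a frequency of some $v$. For this $v$, \eqref{D3} gives $w(\theta_v\xi)\leq k'$, where $b^{k'}\lesssim b^{Ck}$. By Lemma~\ref{Hyper},
\begin{equation}\label{Four}
\|g\|_4\lesssim b^{Ck}\|g\|_2\quad\hbox{if the spectrum of $g$ is contained in that of $u'$.}
\end{equation}

\emph{Step 3: ranges of scales.} An interval of length $2^{-j}$ has scale $j$. Let $V\geq4b^k$ be a large parameter. A scale $j\geq0$ is \emph{critical} for a frequency $\xi$ of $u'$ if $2^j\leq12YV$, or if $2^j$ is within a factor $V$ of $b^a/\theta_v$, where $v$ is any summand of $u$ and $a$ is the position of one of the first $k'+1$ non-zero digits of $\theta_v\xi$. Each $\xi$ has $\lesssim b^{Ck}\log V$ critical scales.

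By \eqref{Quantiles}, the scales of our tree split into $\lesssim b^{Ck}V\log V$ ranges of two kinds. A range of the first kind is a single scale. We make each interval of such a scale a separate tree and put $p_\St=u$. For a range $[j_1,j_2]$ of the second kind, we have $u'=g+g'$, where no frequency of $g$ has a critical scale in the range and $\|g'\|_2^2\leq1/V$.

We claim that any two frequencies of $g$ satisfy
\begin{equation}\label{Dichotomy}
|\xi-\xi'|\leq b2^{j_1}/V\qquad\hbox{or}\qquad|\xi-\xi'|\geq V2^{j_2}/4.
\end{equation}
Choose $\theta=\theta_v$ with $w(\theta\xi)\leq k'$. Let $[a_1,a_2)$ be the set of positions $a$ with $2^{j_1}/V\leq b^a/\theta\leq V2^{j_2}$. These positions are non-negative, so $\theta\xi$ has no non-zero digits there. If the second inequality in \eqref{Dichotomy} fails, then $|\theta\xi-\theta\xi'|<b^{a_2}/4$, and hence $N_{a_2}(\theta\xi')=N_{a_2}(\theta\xi)$. Thus $\theta\xi'$ has at most $k'$ non-zero digits at positions $\geq a_2$. Its next non-zero digit, if any, is among the first $k'+1$, so it lies below $a_1$. Therefore $|\theta\xi-\theta\xi'|\leq b^{a_1}$, which proves the claim.

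\emph{Step 4: freezing.} By \eqref{Dichotomy}, the spectrum of $g$ consists of narrow, well separated clusters. Choose a point in each cluster, and let $\omega(\xi)$ be the point chosen in the cluster of $\xi$. For $y\in\R$, put
\[
p_y(x)=\sum_\xi\hat g(\xi)\,e\big((\xi-\omega(\xi))y\big)\,e(\omega(\xi)x).
\]
Parseval's identity gives $\int_0^1|g(x)-p_{x-s}(x)|^2dx\lesssim V^{-2}$ for $|s|\leq2^{-j_1}$. Averaging over $s$, we find a point $y(I_1)$ in each dyadic interval $I_1\subset I'$ of scale $j_1$ such that
\[
\sum_{I_1}\int_{I_1}|g-p_{y(I_1)}|^2\lesssim V^{-2}.
\]
Let $\St$ consist of the intervals of $\T(I',u)$ that lie in $I_1$ and have scales in $[j_1,j_2]$. The function $p_\St=p_{y(I_1)}$ is $k$-simple on $\St$.

We declare $I\in\St$ exceptional if one of the numbers $\|u-u'\|_I$, $\|g'\|_I$, $\|g-p_\St\|_I$ exceeds $\eps/3$. We use the dyadic maximal inequality, in $L_4$ for $g'$ together with \eqref{Four}, and sum over the ranges. The union of these intervals has measure at most $9/(100R)$ plus a quantity $\lesssim b^{Ck}V^{-1}\log V$. A suitable $V\lesssim b^{Ck}$ makes it less than $1/(4R)$. The total length of the tops does not exceed the number of ranges, which is $\lesssim b^{Ck}$.
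\end{proof}

\subsection{Summation over the trees}
Let $\|f\|_I\leq1$ for all $I$ in a tree $\T$. We claim that
\begin{equation}\label{TreeEstimate}
\Big\|\max_{I\in\T}\M_If\Big\|_{L_q(\R)}\lesssim|I_\T|^{1/q}.
\end{equation}
Put $r_0=f$ and $k_n=2^n$. The only tree of stage $0$ is $\T$. On each tree of stage $n$, apply Lemma~\ref{Structure} with $k=k_{n+1}$ to $5^{-n}r_n$. We get the trees of stage $n+1$ and, on each of them, a splitting $r_n=p_n+r_{n+1}$. Here $p_n$ is $k_{n+1}$-simple, and
\[
\|r_{n+1}\|_I\leq5^{n+1},\qquad E_{k_{n+1}}(r_{n+1},I)\leq5^{n+1}b^{-k_{n+1}}.
\]
Therefore $\|p_n\|_I\lesssim5^n$ and $E_{k_n}(p_n,I)\lesssim5^nb^{-k_n}$. The tops of stage $n+1$ have total length at most $A^{n+1}b^{C2^n}|I_\T|$, where $A\lesssim1$. By Lemma~\ref{Simple} with $k=k_n$,
\[
\Big\|\max_{I\in\T}\M_Ip_n\Big\|_q\lesssim5^nA^{n/q}\,b^{(C/q-\kappa/64)2^n}|I_\T|^{1/q},
\]
where $p_n$ is taken from the tree that contains $I$. These bounds are summable if $q$ is a sufficiently large multiple of $1/\kappa$. This fixes $q$, and then $b_0$.

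By \eqref{Levels}, $|M(\eta)|\lesssim2^{-w(\eta)}$. So, for fixed $I\in\T$ and $t$ fitting $I$, the function $\A_tr_n$ tends to zero in $L_2$ on the set $\{x\mid[x-Yt,x+Yt]\subset I\}$. Since it suffices to consider countably many $t$, inequality \eqref{TreeEstimate} follows.

Now let $f$ be continuous with compact support, and let $A(I)=\sup_{I'\supset I}\|f\|_{I'}$. The intervals with $A(I)>1$ cover a set of measure at most $\|f\|_2^2$. For $a\geq0$, the intervals with $2^{-a-1}<A(I)\leq2^{-a}$ form increasing unions of trees. Their tops are among the maximal intervals with $\|f\|_I>2^{-a-1}$, so their total length is at most $4^{a+1}\|f\|_2^2$. By \eqref{TreeEstimate},
\[
\Big\|\sup_{A(I)\leq1}\M_If\Big\|_q\lesssim\sum_{a\geq0}2^{-a}\big(4^a\|f\|_2^2\big)^{1/q}\lesssim\|f\|_2^{2/q}.
\]
Thus $|\{\M f>1\}|\lesssim\|f\|_2^2$. By monotone convergence, this extends to non-negative lower semicontinuous functions. Any $f\in L_2$ has such a majorant with almost the same norm, which gives the weak type $(2,2)$ in general. In particular, changing $f$ on a null set changes $\M f$ only on a null set. Interpolation with $L_\infty$ finishes the proof of Theorem~\ref{Main}.

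The first claim of Corollary~\ref{Diff} follows by localization and the density of continuous functions. The second one is the weak type inequality for $f={\bf1}_E$.

\section{Comparison with the middle-thirds case}
The rationality of $y_0$ was used only in Lemma~\ref{Cells}. The size of the base matters in the summation over $k$. Frequencies of weight $k$ gain the factor $b^{-\kappa k/4}$, while our estimates lose $b^{Ck/q}$ and $q^{Ck}$. For $b=3$ the gain does not cover this loss, and our argument gives no information on that case of Problem~\ref{Problem}. Nor does it determine the least exponent $p$ in Theorem~\ref{Main}; it is necessary that $p\geq1/\dim\mathcal C$, see \cite{SS}.

\begin{thebibliography}{99}
\bibitem{Bonami} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier {\bf 20} (1970).
\bibitem{Bourgain} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Anal. Math. {\bf 47} (1986).
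\bibitem{BIK} F. Brokering Pinilla, A. Iosevich, B. Krause, \emph{Pointwise convergence of ergodic averages along integer Cantor sets}, arXiv:2607.16064.
\bibitem{Dudley} R. M. Dudley, \emph{The sizes of compact subsets of Hilbert space and continuity of Gaussian processes}, J. Funct. Anal. {\bf 1} (1967).
\bibitem{Grafakos} L. Grafakos, \emph{Classical Fourier Analysis}, 3rd ed., Springer, 2014.
\bibitem{Hochman} M. Hochman, \emph{Some problems on the boundary of fractal geometry and additive combinatorics}, arXiv:1608.02711.
\bibitem{Hoeffding} W. Hoeffding, \emph{A class of statistics with asymptotically normal distribution}, Ann. Math. Statist. {\bf 19} (1948).
\bibitem{Keleti} T. Keleti, \emph{Small union with large set of centers}, arXiv:1701.02762.
\bibitem{Laba} I. \L aba, \emph{Maximal operators and decoupling for $\Lambda(p)$ Cantor measures}, Ann. Fenn. Math. {\bf 46} (2021), 163--186.
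\bibitem{LP} I. \L aba, M. Pramanik, \emph{Maximal operators and differentiation theorems for sparse sets}, Duke Math. J. {\bf 158} (2011).
\bibitem{LT} M. Lacey, C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. {\bf 7} (2000).
\bibitem{MV} H. L. Montgomery, R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) {\bf 8} (1974).
\bibitem{RdF} J. L. Rubio de Francia, \emph{Maximal functions and Fourier transforms}, Duke Math. J. {\bf 53} (1986).
\bibitem{SS} P. Shmerkin, V. Suomala, \emph{New bounds on Cantor maximal operators}, arXiv:2106.14818.
\bibitem{SjSj} P. Sj\"ogren, P. Sj\"olin, \emph{Littlewood--Paley decompositions and Fourier multipliers with singularities on certain sets}, Ann. Inst. Fourier {\bf 31} (1981).
\bibitem{Stein} E. M. Stein, \emph{Maximal functions: spherical means}, Proc. Nat. Acad. Sci. USA {\bf 73} (1976).
\end{thebibliography}
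\end{document}
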